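\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[normalem]{ulem}
\usepackage{enumerate}
\usepackage{longtable}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\dfn}[1]{\emph{\uline{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\la}{\langle}
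\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ad}{ad}

\title{Non-abelian magnetic flux and the existence of stable monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A gauge theory whose group $G$ is spontaneously broken to $H$ is expected to
contain stable magnetic monopoles as soon as $\pi_2(G/H)\ne0$. We prove this for
every compact connected $G$, every Higgs representation, and every potential
with a nondegenerate vacuum that is radially nondecreasing at infinity. No
symmetry is imposed on the fields. More precisely, the Yang--Mills--Higgs energy
on $\R^3$ attains its minimum in every class of magnetic flux that cannot be
split without raising its Coulomb self-energy. These classes come from the
facets of the Voronoi cell of the Goddard--Nuyts--Olive lattice. They do not
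depend on the potential, and they generate the group of all fluxes. The main step
is a proof of Coleman's prediction that non-abelian monopoles attract. As
examples, we obtain a stable monopole of unit charge in grand unified theories,
and one of every nonzero charge when the unbroken group is simple.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background, motivation, and overview}

The magnetic flux of a non-abelian gauge field through a sphere is measured by
sweeping out the sphere with loops and recording their holonomies. The outcome is
a loop in the gauge group, and its homotopy class is the flux. The idea goes back
to Lubkin \cite{Lu} and was developed by Goddard, Nuyts, and Olive \cite{GNO}.
Parzygnat \cite{Pa} identified this class with a surface holonomy in the sense of
Schreiber and Waldorf \cite{SW}. He concluded that it is gauge invariant and that
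the charges of monopoles form an abelian group. These results list the charges
that a monopole could have. They leave open whether any monopole has them.

In a pure gauge theory on $\R^3$, a source of flux has to be inserted by hand as
a singularity. 't~Hooft \cite{tH} and Polyakov \cite{Po} discovered that it can
be smooth, and of finite energy, when a Higgs field breaks a larger group $G$ to
a subgroup $H$. The possible fluxes then form the subgroup $\pi_2(G/H)$ of
$\pi_1(H)$. It has been standard ever since to assert that the theory contains
stable monopoles whenever this group is nonzero, and in particular that every
grand unified theory does (see \cite{GO1}, \cite{Co}). Topology alone does not
prove this. The energy has a positive infimum in each nonzero class, but a
minimizing sequence can break into pieces that run away from each other.

Most existence results are of two kinds. The first kind assumes spherical
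symmetry and reduces the problem to ordinary differential equations. Tyupkin,
Fateev, and Schwarz \cite{TFS} proved existence in this way for $SU(2)$, and
symmetric monopoles for larger groups are studied in \cite{Sc} and \cite{DT}.
This method does not compare a solution with non-symmetric fields, and Brandt and
Neri \cite{BN} found that many symmetric monopoles are unstable when $H$ is
non-abelian. The second kind assumes that the Higgs field is in the adjoint
representation and that the potential vanishes. Minimizers are then obtained from
the first-order Bogomolny equations \cite{JT}, \cite{Ta}, \cite{Ja}, \cite{CN},
which are not available otherwise. More recently, Cheng, Fadel, and Lara
\cite{CFL} obtained nontrivial critical points on $\R^3$ for $SU(2)$ with a
nonzero potential as bubbles of min-max solutions on closed manifolds. We know of
no published theorem that produces minimizers for a general pattern of symmetry
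breaking with a nonzero potential.

In this article we prove such a theorem, and we say in which classes the
minimizers are to be found. For a flux $q\in\pi_2(G/H)\subset\pi_1(H)$, let
$2\pi\sqrt{\nu(q)}$ be the length of the shortest loop in $H$ that represents it.
The number $\pi\nu(q)/R$ is the least energy that a Dirac monopole of flux $q$
has outside a ball of radius $R$. Call $q\ne0$ \emph{indecomposable} if
\be
\nu(q)<\nu(a)+\nu(b)\qquad\text{whenever } q=a+b \text{ with } a,b\neq0 .
\ee
We show that \emph{the energy attains its minimum in every indecomposable class,
whatever the Higgs representation and the potential}, under the two mild
hypotheses of Definition \ref{defn:sector}. The indecomposable classes generate
$\pi_2(G/H)$. Thus a property of the long-range field alone forces the existence
of a smooth monopole whose core cannot be computed.

The proof has two parts. First, a minimizing sequence splits into finitely many
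minimizers whose masses add. This follows the pattern of concentration-compactness
\cite{Li}, and is analogous to the theorem of Sacks and Uhlenbeck \cite{SU} on
minimal spheres and to that of Lin and Yang \cite{LY} on Faddeev knots. Second,
the pieces of an indecomposable charge would attract each other, so there is only
one piece. Coleman \cite{Co} predicted that distant non-abelian monopoles turn
their charges so as to attract, and Gardner and Harvey \cite{GH} used such forces
to argue for bound states in the $SU(5)$ model. The gain in energy at distance
$d$ is only of order $1/d$. This is also the order of the energy in the whole
long-range field, which obeys a nonlinear equation and is not known to be abelian.
Our main task is therefore to replace the field of an unknown minimizer outside a
ball of radius $R$ by an exact Dirac field at a cost $o(1/R)$. We do this by
comparison with radial extensions, an idea familiar from harmonic maps
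\cite{ScU}, together with the instability found in \cite{BN} and analyzed in
\cite{Co}, \cite{GO2}, and \cite{ZHR}.

\subsection{Outline of paper along with main results}

In Section \ref{sec:charges}, we set up the variational problem, review magnetic
flux, and describe the indecomposable charges in terms of a lattice. In Section
\ref{sec:split}, we study minimizing sequences. The flux is followed through weak
limits by averaging the Higgs field with parallel transport. In Section
\ref{sec:existence}, we determine the long-range field of a minimizer, prove that
monopoles attract, and deduce the existence theorem. Section \ref{sec:examples}
contains examples. The Appendix collects the compactness and regularity
statements that we use.

Write $m(q)$ for the infimum of the energy in the class $q$, and call a minimizer
a ground state. The results are as follows.
\begin{itemize}
\item
Theorem \ref{thm:split} shows that every charge $q$ is a finite sum of charges
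$q_i$ of ground states with $m(q)=\sum m(q_i)$.
\item
Theorem \ref{thm:tail} shows that a ground state has the long-range field of the
shortest Dirac monopole in its class. Theorem \ref{thm:attract} uses this to
prove that two ground states bind whenever their charges can be turned to have a
negative inner product.
\item
Theorem \ref{thm:main} is the main result. Every indecomposable charge has a
smooth ground state. Its mass is strictly smaller than that of any collection of
two or more monopoles with the same total charge, and minimizing sequences
converge modulo translations and gauge transformations.
\item
Corollaries \ref{cor:unit}, \ref{cor:roots}, and \ref{cor:simple} give ground
states of unit charge when $\pi_2(G/H)\cong\Z$, for short coroots when $H$ has
maximal rank, and of every charge when $H$ has a simple Lie algebra.
Proposition \ref{prop:sharp} shows that the strict inequality in the definition
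of indecomposability cannot be relaxed.
\end{itemize}

The word ``stable'' always refers to minimality of the energy. We make no claim
about time evolution, uniqueness, or symmetry of the minimizers.

\subsection{Notations and conventions}

Throughout, $G$ is a compact connected Lie group. Its Lie algebra $\fg$ has a
fixed invariant inner product, which encodes the gauge couplings. The curvature
of a connection $A$ is $F_A=dA+\frac12[A\wedge A]$, and
$|F|^2=\sum_{i<j}|F_{ij}|^2$. The open ball of radius $R$ about $x\in\R^3$ is
$\B_R(x)$. We write $\B_R$ and $S_R$ for the ball and sphere about the origin,
and $r=|x|$. On the unit sphere $S^2$, the $L^2$ norm is written $\|\cdot\|$. The
letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Magnetic charges are fluxes of the unbroken group}
\label{sec:charges}

This section is mostly a review. We first describe the theories under
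consideration. We then recall how a field of finite energy acquires a flux, and
we single out the fluxes that appear in the main theorem.

\subsection{Higgs sectors and configurations}

\begin{defn}
\label{defn:sector}
A \dfn{Higgs sector} for $G$ consists of a finite-dimensional real orthogonal
representation $V$, a smooth invariant function $U:V\to[0,\infty)$, and a point
$v\in V$ with $U(v)=0$, such that
\begin{enumerate}[i)]
\item the Hessian of $U$ at $v$ is positive definite on
$N:=(\fg\cdot v)^\perp$, and
\item there is $\rho_0>|v|$ with $\la\nabla U(\phi),\phi\ra\ge0$ whenever
$|\phi|\ge\rho_0$.
\end{enumerate}
The orbit $M:=G\cdot v$ is the \dfn{vacuum manifold} and the stabilizer $H$ of
$v$ is the \dfn{unbroken group}.
\end{defn}

Condition i) says that all physical scalar particles are massive. Condition ii)
holds for every quartic polynomial whose quartic part is positive away from the
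origin. The zero set $\cV:=U^{-1}(0)$ may contain other orbits, and $H$ need not
be connected. We write $K$ for the identity component of $H$, $\fh$ for its Lie
algebra, and $\fm:=\fh^\perp\subset\fg$.

Fix $\delta>0$ so small that the open $2\delta$-neighborhood of $M$ is a tubular
neighborhood containing no other zeros of $U$, and that
\be
\label{eq:mass}
c|n|^2\le U(v+n)\le C|n|^2\qquad\text{for } n\in N,\ |n|\le\delta .
\ee
Let $\cN$ be the open $\delta$-neighborhood of $M$ and $\Pi:\cN\to M$ the
nearest-point projection, which is equivariant. Note that $\cN$ is open and
closed in the open $\delta$-neighborhood of $\cV$.

\begin{defn}
A \dfn{pair} $u=(A,\Phi)$ is a connection $A$ on a principal $G$-bundle over
$\R^3$ together with a section $\Phi$ of the associated bundle with fiber $V$.
Its \dfn{energy} is
\be
E(u):=\int_{\R^3}e(u),\qquad e(u):=|F_A|^2+|D_A\Phi|^2+U(\Phi).
\ee
A \dfn{configuration} is a smooth pair of finite energy with
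$\dist(\Phi(x),M)\to0$ as $|x|\to\infty$. It is a \dfn{solution} if the first
variation of $E$ vanishes in all compactly supported directions, that is, if it
satisfies the Yang--Mills--Higgs equations.
\end{defn}

Bundles over $\R^3$ are trivial, and we trivialize them whenever convenient. For
a configuration, $\Pi\Phi$ is then a map from each large sphere to $M$. Its free
homotopy class is gauge invariant, since $G$ is connected and a gauge
transformation on a ball is homotopic to the identity.

\begin{defn}
Let $\Gamma:=\pi_2(M,v)$. A configuration \dfn{has charge} $q\in\Gamma$ if, on
large spheres, $\Pi\Phi$ is freely homotopic to a representative of $q$. Set
\be
m(q):=\inf\{E(u)\ |\ u\text{ is a configuration of charge }q\}.
\ee
A \dfn{ground state} of charge $q$ is a configuration of charge $q$ and energy
$m(q)$.
\end{defn}

A ground state is a solution. The constant pair $(0,v)$ shows that $m(0)=0$. If
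$H$ is connected, a configuration has exactly one charge. In general its charges
form an orbit of the finite group $\pi_0(H)$.

\subsection{Magnetic flux and Dirac monopoles}
\label{sec:flux}

Let $P$ be a principal $K$-bundle with connection over $S^2$. Its \dfn{flux} is
the class in $\pi_1(K)$ of the loop of holonomies along a family of based loops
sweeping out the sphere. Equivalently, it is the surface holonomy of the
path-curvature 2-functor for the universal cover of $K$ \cite[Section 5]{Pa}. It
does not depend on the connection, and it determines $P$ up to isomorphism.

A map $S^2\to M$ pulls back $G\to G/H$ to an $H$-bundle, and each connected
component of that bundle is a $K$-bundle. Since $\pi_2(G)=0$, the exact homotopy
sequence shows that taking the flux identifies
\be
\Gamma\cong\ker\big(\pi_1(K)\to\pi_1(G)\big).
\ee
The fluxes of the various components are exactly the classes in $\Gamma$ that are
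freely homotopic to the given map. So a configuration has charge $q$ if and only
if its Higgs field reduces the bundle near infinity to a $K$-bundle of flux $q$.

Let $T\subset K$ be a maximal torus with Lie algebra $\ft$ and Weyl group $\cW$.
We regard the roots $\alpha$ of $K$ as real linear forms on $\ft$, so that
$\ad Q$ acts on a root space by $i\alpha(Q)$. Let
$\Lambda:=\{Q\in\ft\,|\,\exp(2\pi Q)=1\}$, and let $\Lambda_0\subset\Lambda$ be
generated by the coroots $\alpha^\vee$. Sending $Q$ to the class $[Q]$ of the
loop $s\mapsto\exp(2\pi sQ)$ gives $\Lambda/\Lambda_0\cong\pi_1(K)$, and $\cW$
acts trivially on this quotient. The \dfn{magnetic lattice} is
\be
L:=\{Q\in\Lambda\ |\ [Q]\in\Gamma\},\qquad\text{so that}\qquad
\Gamma=L/\Lambda_0 .
\ee

The \dfn{unit Dirac connection} is the rotation-invariant connection on the Hopf
bundle over $S^2$ with curvature $\frac i2\mathrm{vol}$. For $Q\in\Lambda$, the
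homomorphism $e^{i\theta}\mapsto\exp(\theta Q)$ turns it into a connection $B_Q$
on a $K$-bundle $P_Q$, with
\be
F_{B_Q}=\tfrac12Q\,\mathrm{vol},\qquad\|F_{B_Q}\|^2=\pi|Q|^2 .
\ee
We orient the sweep-out so that $P_Q$ has flux $[Q]$. If $w\in\cW$, then $B_{wQ}$
is isomorphic to $B_Q$.

\begin{defn}
Let $Q\in L$. A configuration is \dfn{Dirac of type $Q$ outside $\B_R$} if, over
$\{r\ge R\}$, it is isomorphic to the pair given by the radial pullback of $B_Q$
and the Higgs field $v$.
\end{defn}

Such a configuration has charge $[Q]$, and its energy outside $\B_R$ is
$\pi|Q|^2/R$. One exists for every $Q\in L$, because the $G$-bundle induced by
$P_Q$ is trivial. Hence $m(q)<\infty$ for all $q\in\Gamma$.

\subsection{Indecomposable charges}

\begin{defn}
\label{defn:indec}
The \dfn{Coulomb self-energy} of $q\in\Gamma$ is
\be
\nu(q):=\min\{|Q|^2\ |\ Q\in L,\ [Q]=q\}.
\ee
A nonzero $q$ is \dfn{indecomposable} if $\nu(q)<\nu(a)+\nu(b)$ for all nonzero
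$a,b\in\Gamma$ with $a+b=q$. A vector $Q\in L$ is \dfn{minuscule} if
$|\alpha(Q)|\le1$ for all roots $\alpha$ of $K$. A nonzero $Q\in L$ is a
\dfn{facet vector} if $\la X,Y\ra<0$ for all nonzero $X,Y\in L$ with $X+Y=Q$.
\end{defn}

The last condition says that $Q/2$ is strictly closer to $0$ and $Q$ than to all
other lattice points. So the facet vectors are the lattice vectors that define
the facets of the Voronoi cell of $L$ \cite[Chapter 21]{CS}. The first part of
the next lemma is well known \cite{GO2}, \cite{Co}.

\begin{lem}
\label{lem:lattice}
The following hold.
\begin{enumerate}[i)]
\item The minuscule vectors in a class $q$ are the shortest vectors in that
class, and they form one orbit of $\cW$.
\item If $Q_1,\dots,Q_p$ are minuscule, then $\sum w_iQ_i$ is minuscule for
suitable $w_i\in\cW$.
\item A nonzero class is indecomposable if and only if its minuscule
representatives are facet vectors. Every facet vector outside $\Lambda_0$ is
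minuscule.
\item The indecomposable classes generate $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
i) We have $|Q-\alpha^\vee|^2=|Q|^2-(\alpha(Q)-1)|\alpha^\vee|^2$, so a shortest
vector is minuscule. A dominant minuscule vector lies in the closed fundamental
alcove, which meets every orbit of $\Lambda_0\rtimes\cW$ exactly once
\cite[Ch.~VI, \S2]{Bo}. Each class is one such orbit, so it contains exactly one
dominant minuscule vector.

ii) If $X$ and $-Y$ are dominant and minuscule, then $\alpha(X)\in\{0,1\}$ and
$\alpha(Y)\in\{-1,0\}$ for every positive root. Thus $X+Y$ is minuscule. Now use
induction on $p$.

iii) Let $Q$ be shortest in $q\ne0$. Suppose $Q=X+Y$ with $X,Y\in L$ nonzero and
$\la X,Y\ra\ge0$. Then $|X|^2+|Y|^2\le|Q|^2$, so neither $X$ nor $Y$ lies in $q$.
Hence $[X]$ and $[Y]$ are nonzero, and $\nu([X])+\nu([Y])\le\nu(q)$. Conversely,
suppose $q=a+b$ with $a,b\ne0$ and $\nu(a)+\nu(b)\le\nu(q)$. By ii), there are
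minuscule representatives $X$ of $a$ and $Y$ of $b$ with $X+Y$ minuscule. Then
$2\la X,Y\ra=\nu(q)-\nu(a)-\nu(b)\ge0$, so $X+Y$ is not a facet vector, and
neither is its Weyl conjugate $Q$. For the last claim, if $\alpha(Q)\ge2$ and
$Q\ne\alpha^\vee$, then
$\la\alpha^\vee,Q-\alpha^\vee\ra=\frac12(\alpha(Q)-2)|\alpha^\vee|^2\ge0$.

iv) A nonzero class that is not indecomposable is the sum of two classes with
smaller $\nu$. The values of $\nu$ form a discrete set, so induction applies.
\end{proof}

\section{Minimizing sequences split into monopoles}
\label{sec:split}

In this section, we show that a minimizing sequence can fail to converge only by
breaking into finitely many ground states. We first control the charge under weak
limits. We then describe how to modify a solution near infinity and how to place
several solutions side by side.

\subsection{The averaged Higgs field}

In three dimensions, small energy on a ball does not force $\Phi$ to be close to
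a vacuum at every point. We therefore work with an average. For a smooth pair,
let $\tau_{x,y}$ be parallel transport along the segment from $y$ to $x$, and set
\be
\Phi^s(x):=\frac1{|\B_1|}\int_{\B_1}\tau_{x,x+sz}\,\Phi(x+sz)\,dz,
\qquad0\le s\le1 .
\ee
This is gauge covariant and continuous in $(x,s)$, and $\Phi^0=\Phi$. We call
$\bar\Phi:=\Phi^1$ the \dfn{averaged Higgs field}.

\begin{lem}
\label{lem:average}
Let $\rho>0$. In the following, all pairs are smooth and satisfy $|\Phi|\le\rho$.
\begin{enumerate}[i)]
\item There is $\epsilon_0>0$, independent of the pair, such that
$\int_{\B_1(x)}e(u)<\epsilon_0$ implies $\dist(\bar\Phi(x),\cV)<\delta$.
\item If $u$ is a configuration, then $\bar\Phi$ takes values in $\cN$ outside a
ball, and $\Pi\bar\Phi$ is homotopic to $\Pi\Phi$ on all large spheres.
\item If $A_k\to A$ in $L^4_\loc$ and $\Phi_k\to\Phi$ in $L^1_\loc$, then
$\bar\Phi_k\to\bar\Phi$ locally uniformly.
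\end{enumerate}
\end{lem}

\begin{proof}
Fix $x$, translate it to the origin, and use the radial gauge. Then $\Phi^s(0)$
is the ordinary mean of $\Phi$ over $\B_s$, and
$|A(y)|\le Cs\int_0^1t|F_A(ty)|\,dt$ on $\B_s$. Since
$\|F_A(t\,\cdot)\|_{L^2(\B_s)}\le t^{-3/2}\|F_A\|_{L^2(\B_s)}$, we get
$\|A\|_{L^2(\B_s)}\le Cs\|F_A\|_{L^2(\B_s)}$. From $d\Phi=D_A\Phi-A\Phi$ it
follows that $\int_{\B_s}|d\Phi|^2\le C\int_{\B_s}e(u)$, with $C$ depending on
$\rho$. The Poincar\'e inequality now gives, for $0<s\le1$,
\be
\label{eq:poincare}
\dist(\Phi^s(x),\cV)^2\le\frac Cs\int_{\B_s(x)}e(u)
+\frac2{|\B_s|}\int_{\B_s(x)}\dist(\Phi,\cV)^2 .
\ee

i) By compactness, $\dist(\phi,\cV)^2\le\delta^2/4+CU(\phi)$ for
$|\phi|\le\rho$. Insert this in (\ref{eq:poincare}) with $s=1$.

ii) Let $R_0$ be large. Put $f(R):=\int_{S_R}e(u)$ for $R\ge R_0-1$ and $f:=0$
otherwise. By the weak-type inequality for the maximal function on $\R$, there is
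$R\in[R_0,R_0+1]$ such that $s^{-1}\int_{R-s}^{R+s}f\le C\int f$ for all $s>0$.
As $R_0\to\infty$, both terms on the right of (\ref{eq:poincare}) therefore tend
to zero, uniformly in $x\in S_R$ and $s$. So for large $R_0$, the homotopy
$\Phi^s|_{S_R}$ stays within distance $\delta$ of $\cV$. It starts in $\cN$,
hence remains in $\cN$. By i), $\bar\Phi$ is within distance $\delta$ of $\cV$ on
the whole exterior of a large ball. That exterior is connected, and the claim
follows.

iii) Parallel transport is orthogonal, so the transports of $A_k$ and $A$ along a
segment differ by at most $C$ times the integral of $|A_k-A|$ along it.
Integration in polar coordinates gives
\[
|\bar\Phi_k(x)-\bar\Phi(x)|\le C\int_{\B_1(x)}
\left(|\Phi_k-\Phi|(y)+\rho\,\frac{|A_k-A|(y)}{|y-x|^2}\right)dy .
\]
The function $|y|^{-2}$ is in $L^{4/3}(\B_1)$, so H\"older's inequality finishes
the proof.
\end{proof}

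\subsection{Limits of minimizing sequences}

We call a minimizing sequence $(A_k,\Phi_k)$ for $m(q)$ \dfn{bounded} if
$\sup_k\sup_{\R^3}|\Phi_k|<\infty$. Bounded minimizing sequences exist. Indeed,
let $\theta$ be smooth with $\theta(s)=s$ for $s\le\rho_0$, $0\le\theta'\le1$,
and $\theta\le\rho_0+1$. The map $\phi\mapsto\theta(|\phi|)\phi/|\phi|$ is
equivariant and $1$-Lipschitz, and by Definition \ref{defn:sector} ii) it does
not increase $U$. Composing $\Phi$ with it preserves the charge and does not
increase the energy.

\begin{prop}
\label{prop:profiles}
Let $u_k$ be a bounded minimizing sequence for $m(q)$. After passing to a
subsequence, there are $p\ge0$, solutions $u^1,\dots,u^p$ of nonzero charges
$q_1,\dots,q_p$, points $x_k^i\in\R^3$, and smooth gauge transformations $g_k^i$
such that $g_k^i\cdot u_k(\,\cdot+x_k^i)\to u^i$ weakly in $W^{1,2}_\loc$, and
\be
q=\sum_{i=1}^pq_i,\qquad\sum_{i=1}^pE(u^i)\le m(q).
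\ee
\end{prop}

\begin{proof}
Let $Z_k$ be the set of points $x$ with $\int_{\B_1(x)}e(u_k)\ge\epsilon_0$. A
maximal $2$-separated subset of $Z_k$ has at most $E(u_k)/\epsilon_0$ points.
Pass to a subsequence along which their number is constant and their mutual
distances converge in $[0,\infty]$, and group together those that stay at bounded
distance. This gives points $x_k^1,\dots,x_k^p$ and a number $R_1$ with
\[
Z_k\subset\bigcup_i\B_{R_1}(x_k^i),\qquad|x_k^i-x_k^j|\to\infty\quad(i\ne j).
\]

Fix $i$ and translate $x_k^i$ to the origin. By Theorem \ref{thm:uhlenbeck}, we
may assume after smooth gauge transformations that $A_k\to A^i$ weakly in
$W^{1,2}_\loc$. The $\Phi_k$ are then bounded in $W^{1,2}_\loc\cap L^\infty$, and
we may assume that they converge weakly to $\Phi^i$. By Rellich's theorem both
sequences converge in $L^4_\loc$. Therefore $F_{A_k}$ and $D_{A_k}\Phi_k$
converge weakly in $L^2_\loc$ to $F_{A^i}$ and $D_{A^i}\Phi^i$, while $U(\Phi_k)$
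and $\nabla U(\Phi_k)$ converge in $L^1_\loc$. Put $u^i:=(A^i,\Phi^i)$. Lower
semicontinuity on disjoint balls of any fixed radius gives
$\sum_iE(u^i)\le m(q)$.

Let $\xi=(a,\phi)$ be smooth and compactly supported. Uniformly in $k$ and
$|\lambda|\le1$,
\[
m(q)\le E(u_k+\lambda\xi)\le E(u_k)+\lambda\,dE_{u_k}(\xi)+C\lambda^2,
\]
where
\[
dE_{u}(\xi)=\int2\la F_A,d_Aa\ra+2\la D_A\Phi,a\Phi+D_A\phi\ra
+\la\nabla U(\Phi),\phi\ra .
\]
The convergences above give $dE_{u_k}(\xi)\to dE_{u^i}(\xi)$. Letting
$k\to\infty$ and then $\lambda\to0$ from both sides shows that $dE_{u^i}(\xi)=0$.
By Lemma \ref{lem:regularity} and Remark \ref{rmk:smoothgauge}, we can change the
gauges so that $u^i$ is smooth, and $e(u^i)\to0$ at infinity. In particular,
$\dist(\Phi^i,\cV)\to0$ and $|\bar\Phi^i-\Phi^i|\to0$ at infinity.

For large $k$, the complement of $\bigcup_i\B_{R_1}(x_k^i)$ is connected. By
Lemma \ref{lem:average} i) and ii), $\bar\Phi_k$ takes values in $\cN$ there. By
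Lemma \ref{lem:average} iii), $\bar\Phi^i$ takes values in the closure of $\cN$
outside $\B_{R_1}$. The other zeros of $U$ are at distance at least $2\delta$
from $M$, so $\dist(\Phi^i,M)\to0$. Thus $u^i$ is a configuration and a solution.

Choose $R\ge R_1$ so large that, for every $i$, the map $\Pi\bar\Phi^i$ is
defined on $S_R$ and is homotopic there to $\Pi\Phi^i$. Then fix a large $k$. On
$\partial\B_R(x_k^i)$, the map $\Pi\bar\Phi_k$ is freely homotopic to
$\Pi\bar\Phi^i|_{S_R}$, again by Lemma \ref{lem:average} iii). On a sphere
enclosing all these balls, it is freely homotopic to $q$, and it is defined in
between. In $\pi_2$ of a ball with disjoint balls removed, the outer sphere is
the sum of the inner ones. Hence $q=\sum q_i$, where $q_i$ is a charge of $u^i$.
Finally, discard the indices with $q_i=0$.
\end{proof}

\subsection{The field far from a solution}
\label{sec:far}

Let $u$ be a solution of charge $q$. Outside a large ball $\B_{R_0}$, the field
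$\Pi\Phi$ reduces the bundle to $H$. Let $P$ be a component of this reduction
with flux $q$. On $P$ we can write
\be
A=B+W,\qquad\Phi=v+n,
\ee
where $B$ is a connection on $P$, $W$ is a $1$-form with values in
$P\times_K\fm$, and $n$ is a section of $P\times_KN$. We call $W$ and $n$ the
\dfn{massive fields}. For any such triple $(B,W,n)$,
\be
\label{eq:unitary}
F_A=F_B+d_BW+\tfrac12[W\wedge W],\qquad D_A\Phi=D_Bn+Wv+Wn .
\ee
Here $F_B\perp d_BW$, $D_Bn\perp Wv$, and $|Wv|\ge c|W|$. Set
\be
\mu:=|d_BW|^2+|D_Bn|^2+|W|^2+|n|^2 .
\ee
At a point where $|F_B|,|W|,|n|\le\eta\le1$, expanding (\ref{eq:unitary}) gives
\[
e=|F_B|^2+|d_BW|^2+|D_Bn|^2+|Wv|^2+U(v+n)+O(\eta\mu).
\]
For a small fixed $\eta$, this and (\ref{eq:mass}) imply
\be
\label{eq:compare}
c\mu\le e-|F_B|^2\le C\mu .
\ee
For our solution, $e(u)\to0$ at infinity by Lemma \ref{lem:regularity}. Then
(\ref{eq:unitary}) shows in turn that $n$, $W$, and $F_B$ tend to zero. After
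increasing $R_0$, they are all bounded by $\eta$ outside $\B_{R_0}$. In
particular, $|F_B|^2$ and
\be
\cM(R):=\int_{r>R}\mu
\ee
are controlled by the energy: $|F_B|^2$ is integrable and $\cM(R)\to0$.

Put $t:=\log r$. Radial parallel transport identifies $P$ with the pullback of a
$K$-bundle $P_0$ over $S^2$, and $B$ with a smooth path $B(t)$ of connections on
$P_0$. We have $\int_{r>e^t}|F_B|^2=e^{-t}y(t)$, where
\be
\label{eq:y}
y(t):=\int_0^\infty e^{-s}\big(\|F_{B(t+s)}\|^2+\|\dot B(t+s)\|^2\big)\,ds .
\ee

\begin{defn}
An \dfn{admissible path} is a continuous, piecewise $C^1$, eventually constant
map $\beta$ from $[0,\infty)$ to the $W^{1,2}$ connections on $P_0$. Its
\dfn{cost} is
\be
J(\beta):=\int_0^\infty e^{-s}\big(\|F_{\beta(s)}\|^2+\|\dot\beta(s)\|^2\big)\,ds .
\ee
\end{defn}

The cost does not change when one gauge transformation is applied to the whole
path.

\begin{lem}
\label{lem:surgery}
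Let $u$ be a solution of charge $q$, and let $R=e^t\ge R_0+1$. With constants
independent of $R$, the following hold.
\begin{enumerate}[i)]
\item There is a configuration $u^R$ of charge $q$ with
\[
E(u^R)\le E(u)+C\big(\cM(R-1)-\cM(R)\big)-c\,\cM(R).
\]
\item Let $\beta$ be admissible with $\beta(0)=B(t)$, and let $\epsilon>0$. There
is a configuration $u'$ of charge $q$ with
\[
E(u')\le E(u)+C\cM(R-1)+\frac{J(\beta)-y(t)}R+\epsilon .
\]
If $\beta$ is a piecewise linear path of smooth connections which, for
$s\ge\ell$, is constant and isomorphic to $B_Q$, then $u'$ can be taken to be
Dirac of type $Q$ outside the ball of radius $2Re^\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
i) Let $\chi$ be a cutoff with $\chi=1$ on $\B_{R-1}$, $\chi=0$ outside $\B_R$,
and $|d\chi|\le2$. Replace $(B,W,n)$ by $(B,\chi W,\chi n)$. This does not change
$\Pi\Phi$. On the shell $\B_R\setminus\B_{R-1}$, the new $\mu$ is at most $C$
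times the old one, and outside $\B_R$ it vanishes. Apply (\ref{eq:compare}) to
both triples.

ii) Outside $\B_R$, the configuration $u^R$ has no massive fields and has energy
$y(t)/R$. Replace $B(t+s)$ there by $\beta(s)$. The new energy outside $\B_R$ is
$J(\beta)/R$, and $\Pi\Phi$ is unchanged. To obtain a smooth configuration,
mollify $\beta(s)-\beta(0)$ on $S^2$ and round off the finitely many corners in
$s$, including the one at $s=0$. The curvature is a continuous map from $W^{1,2}$
to $L^2$, so this changes the cost by an arbitrarily small amount. In the last
case of the statement, only the rounding is needed.
\end{proof}

\begin{cor}
\label{cor:roughdirac}
Let $u$ be a solution of charge $q=[Q]$, and let $\epsilon>0$. There is a
configuration of energy at most $E(u)+\epsilon$ that is Dirac of type $Q$ outside
some ball.
\end{cor}

\begin{proof}
The function $e^{-t}\|F_{B(t)}\|^2$ is integrable. So there is a large $t$ at
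which both this function and $\cM(e^t-1)$ are as small as we wish. Identify $P_0$
with $P_Q$. Let $\beta$ stay at $B(t)$ until time $\ell-1$, move linearly to
$B_Q$ during $[\ell-1,\ell]$, and remain there. Then
$J(\beta)\to\|F_{B(t)}\|^2$ as $\ell\to\infty$. Apply Lemma \ref{lem:surgery} ii).
\end{proof}

\subsection{Superposition}

Fields that are Dirac outside a ball can be added, since all of them take values
in the same torus there.

\begin{lem}
\label{lem:superpose}
For $1\le i\le p$, let $u_i$ be Dirac of type $Q_i$ outside $\B_R$. Let
$z_1,\dots,z_p\in\R^3$ have mutual distances at least $d\ge8R$. There is a
configuration of charge $\sum[Q_i]$ and energy
\be
\sum_iE(u_i)+2\pi\sum_{i<j}\frac{\la Q_i,Q_j\ra}{|z_i-z_j|}
+O\!\left(\frac{R^3}{d^4}\right).
\ee
The implied constant depends only on $Q_1,\dots,Q_p$.
\end{lem}

\begin{proof}
Let $a_j$ be the unit Dirac connection centered at $z_j$. Its magnetic field is
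\[
b_j=\frac{x-z_j}{2|x-z_j|^3}=-\nabla\frac1{2|x-z_j|}.
\]
For $i\ne j$, the radial trivialization on $\B_{3R}(z_i)$ expresses $a_j$ by a
potential $\gamma_{ij}$ with $|\gamma_{ij}|\le CR/d^2$. Let $\chi_i$ be a cutoff
supported in $\B_{2R}(z_i)$, equal to $1$ on $\B_{3R/2}(z_i)$, with
$|d\chi_i|\le C/R$. Set $\gamma_j:=\sum_{i\ne j}\chi_i\gamma_{ij}$ and
$a_j':=a_j-\gamma_j$. The connection $a_j'$ is trivial on $\B_{3R/2}(z_i)$ for
$i\ne j$. Its field is $b_j'=b_j-\curl\gamma_j$, and $|\curl\gamma_j|\le C/d^2$.

On $\Omega:=\R^3\setminus\bigcup_i\B_R(z_i)$, take the Higgs field $v$ and the
$T$-connection induced from $(a_1',\dots,a_p')$ by the homomorphism
$U(1)^p\to T$ determined by the $Q_j$. On the collar
$R\le|x-z_i|<3R/2$, this pair is isomorphic to the translate of $u_i$, so we can
glue that translate in. The result is a configuration of charge $\sum[Q_i]$ and
energy
\[
\sum_i\Big(E(u_i)-\frac{\pi|Q_i|^2}R\Big)
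+\sum_{i,j}\la Q_i,Q_j\ra\int_\Omega b_i'\cdot b_j' .
\]
The fields $b_j'$ and $b_j$ differ only on the balls $\B_{2R}(z_i)$ with
$i\ne j$, where both are $O(d^{-2})$. Hence
$\int_\Omega|b_j'|^2=\pi/R+O(R^3/d^4)$. For $i\ne j$, the product
$b_i'\cdot b_j'$ vanishes on each removed ball, so we may integrate it over
$\R^3$. The distributional gradient $b_i$ is orthogonal to the curl of the
compactly supported smooth field $\gamma_j$. Therefore
\[
\int_\Omega b_i'\cdot b_j'
=\int_{\R^3}b_i\cdot b_j+\int_{\R^3}\curl\gamma_i\cdot\curl\gamma_j
=\frac\pi{|z_i-z_j|}+O\!\left(\frac{R^3}{d^4}\right).\qedhere
\]
\end{proof}

\begin{thm}
\label{thm:split}
For all $a,b\in\Gamma$, we have $m(a+b)\le m(a)+m(b)$. For every $q\in\Gamma$,
the solutions $u^i$ of Proposition \ref{prop:profiles} are ground states, and
\be
q=\sum_iq_i,\qquad m(q)=\sum_im(q_i).
\ee
\end{thm}

\begin{proof}
Take finitely many solutions. Apply Corollary \ref{cor:roughdirac} to each, and
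then Lemma \ref{lem:superpose} with $d\to\infty$. This shows that $m$ of the sum
of their charges is at most the sum of their energies. Applying this to all the
solutions that Proposition \ref{prop:profiles} provides for $a$ and for $b$ gives
$m(a+b)\le m(a)+m(b)$. For a general $q$, we obtain
\[
m(q)\le\sum_im(q_i)\le\sum_iE(u^i)\le m(q),
\]
so equality holds throughout.
\end{proof}

\section{The attraction of monopoles and the existence theorem}
\label{sec:existence}

Corollary \ref{cor:roughdirac} gives no relation between the cost of making a
field Dirac and the radius at which this happens. It therefore cannot detect the
Coulomb term in Lemma \ref{lem:superpose}. In this section, we prove the sharp
form of that corollary for ground states, and we draw the consequences.

\subsection{The long-range field of a ground state}

We begin with the instability of Brandt and Neri \cite{BN}, in the form that we
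need. For an $\ad P_Q$-valued $1$-form $a$ on $S^2$, the coefficient of
$\lambda^2$ in $\|F_{B_Q+\lambda a}\|^2$ is
\be
\mathcal H(a):=\|d_{B_Q}a\|^2+\int_{S^2}\la F_{B_Q},[a\wedge a]\ra .
\ee

\begin{lem}
\label{lem:BN}
If $Q\in L$ is not minuscule, there is a smooth $a\ne0$ with
$\mathcal H(a)\le-\|a\|^2$.
\end{lem}

\begin{proof}
Write $B=B_Q$. The complexification of $\ad P_Q$ has a parallel line subbundle of
degree $|\alpha(Q)|$ for each root $\alpha$, and one of these degrees is at least
$2$. The canonical bundle of $S^2$ has degree $-2$, so that line bundle has a
nonzero holomorphic $1$-form $\zeta$. Then $a:=\zeta+\bar\zeta$ is nonzero and
satisfies $d_Ba=0$ and $d_B^*a=0$. On the unit sphere, the Weitzenb\"ock formula
\cite{BL} reads
\[
\|d_Ba\|^2+\|d_B^*a\|^2=\|\nabla^Ba\|^2+\|a\|^2+\int_{S^2}\la F_B,[a\wedge a]\ra .
\]
Hence $\mathcal H(a)=-\|\nabla^Ba\|^2-\|a\|^2$.
\end{proof}

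\begin{thm}
\label{thm:tail}
Let $u$ be a ground state of charge $q$, and let $Q$ be a minuscule
representative of $q$. As $R\to\infty$, the following hold.
\begin{enumerate}[i)]
\item The massive energy $\cM(R)$ decays exponentially, the connection
$B(\log R)$ converges in $L^2(S^2)$ modulo gauge to $B_Q$, and
$R\int_{r>R}e(u)\to\pi\nu(q)$.
\item There are configurations $u_R$, Dirac of type $Q$ outside $\B_R$, with
\[
E(u_R)\le m(q)+o(1/R).
\]
\end{enumerate}
\end{thm}

\begin{proof}
We use the notation of Section \ref{sec:far} and proceed in five steps.

\emph{Step 1: $B$ almost minimizes the cost.} Since $E(u^R)\ge E(u)$, Lemma
\ref{lem:surgery} i) gives $\cM(R)\le\frac C{C+c}\cM(R-1)$. Thus
$\cM(R)\le Ce^{-\kappa R}$ for some $\kappa>0$. Lemma \ref{lem:surgery} ii) now
shows that
\be
\label{eq:almost}
y(t)\le J(\beta)+\omega(t),\qquad\omega(t):=Ce^t\exp(-\kappa e^t),
\ee
for every admissible path $\beta$ that starts at a connection smoothly gauge
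equivalent to $B(t)$.

\emph{Step 2: monotonicity.} The constant path in (\ref{eq:almost}) gives
$y(t)\le\|F_{B(t)}\|^2+\omega(t)$. By (\ref{eq:y}),
\be
\label{eq:mono}
y'=y-\|F_B\|^2-\|\dot B\|^2\le\omega-\|\dot B\|^2 .
\ee
Since $y\ge0$ and $\omega$ is integrable, $y(t)$ has a finite limit $y_\infty$
and $\int^\infty\|\dot B\|^2dt<\infty$. Integrating the equality in
(\ref{eq:mono}) then gives $\int_{t}^{t+1}\|F_{B(s)}\|^2ds\to y_\infty$ as
$t\to\infty$.

\emph{Step 3: the limit at infinity.} Let $R_k\to\infty$ be any sequence. By Step
2, there are $t_k\in[\log R_k-2,\log R_k-1]$ with
$\|F_{B(t_k)}\|^2\le y_\infty+o(1)$. By Theorem \ref{thm:uhlenbeck}, after
passing to a subsequence there are smooth gauge transformations $g_k$ such that
$B_k:=g_k\cdot B(t_k)$ converges weakly in $W^{1,2}$, and strongly in $L^2$, to a
connection $B_\infty$. It satisfies $\|F_{B_\infty}\|^2\le y_\infty$.

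Let $\sigma_k$ be the linear path from $B_k$ to $B_\infty$, traversed in time
$\ell_k:=\|B_k-B_\infty\|+1/k$. Its speed in $L^2$ is at most $1$. Its curvature
is bounded in $L^2$, because the $B_k$ are bounded in $W^{1,2}$. If $\beta$ is an
admissible path starting at $B_\infty$, then $\sigma_k$ followed by $\beta$ has
cost at most $C\ell_k+J(\beta)$. Letting $k\to\infty$ in (\ref{eq:almost}) gives
$y_\infty\le J(\beta)$. The constant path at $B_\infty$ has cost
$\|F_{B_\infty}\|^2\le y_\infty$. We conclude that
$y_\infty=\|F_{B_\infty}\|^2$, and that \emph{the constant path has the least
cost among all admissible paths starting at $B_\infty$.}

\emph{Step 4: the limit is $B_Q$.} Compare the constant path with
$B_\infty+\lambda f(s)a$, where $a$ is smooth and $f\in C_c^\infty(0,\infty)$.
The terms of first order in $\lambda$ show that $B_\infty$ is a weak Yang--Mills
connection. By Lemma \ref{lem:sphere} and Remark \ref{rmk:smoothgauge}, we may
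choose the $g_k$ so that $B_\infty$ is smooth and isomorphic to $B_{Q'}$, where
$[Q']=q$. Step 3 applies to this choice as well. The terms of second order give
\[
\int_0^\infty e^{-s}\big(f^2\,\mathcal H(a)+\dot f^2\|a\|^2\big)\,ds\ge0 .
\]
Suppose that $Q'$ is not minuscule. Take $a$ from Lemma \ref{lem:BN} and write
$f=e^{s/2}h$. Then the inequality implies
$\int_0^\infty(\dot h^2-\frac34h^2)\,ds\ge0$ for all $h\in C_c^\infty(0,\infty)$.
This is false for slowly varying $h$. So $Q'$ is minuscule. By Lemma
\ref{lem:lattice} i), it is Weyl conjugate to $Q$, and
$y_\infty=\pi|Q|^2=\pi\nu(q)$.

\emph{Step 5: conclusion.} By (\ref{eq:compare}) and Step 1, we have
$R\int_{r>R}e(u)=y(\log R)+o(1)$, which tends to $\pi\nu(q)$. By Step 2,
$\|B(\log R_k)-B(t_k)\|\to0$, so $g_k\cdot B(\log R_k)\to B_\infty$ in $L^2$.

Next, apply Lemma \ref{lem:surgery} ii) at radius $e^{t_k}$, with
$\epsilon=R_k^{-2}$, to the path $g_k^{-1}\cdot\sigma_k$ continued as a constant.
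For large $k$ we have $2e^{t_k+\ell_k}\le R_k$. So the resulting configuration is
Dirac of type $Q$ outside $\B_{R_k}$, and its energy is at most
\[
m(q)+e^{-t_k}\big(\omega(t_k)+C\ell_k+y_\infty-y(t_k)\big)+R_k^{-2}
=m(q)+o(1/R_k).
\]
We have shown that every sequence $R_k\to\infty$ has a subsequence along which
the remaining assertions hold. Hence they hold as $R\to\infty$.
\end{proof}

In the language of \cite{GNO}, part i) says that the magnetic charge of a ground
state is the Weyl orbit of $Q$.

\subsection{Non-abelian monopoles attract}

\begin{thm}
\label{thm:attract}
Suppose that the charges $a,b\in\Gamma$ have ground states, and let $X$ and $Y$
be minuscule representatives of $a$ and $b$. If $\la X,wY\ra<0$ for some
$w\in\cW$, then
\be
m(a+b)<m(a)+m(b).
\ee
\end{thm}

\begin{proof}
The vector $wY$ is also a minuscule representative of $b$. Theorem \ref{thm:tail}
ii) provides configurations that are Dirac of types $X$ and $wY$ outside $\B_R$.
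Superpose them at distance $d=\lambda R$, where $\lambda\ge8$ is fixed. By Lemma
\ref{lem:superpose},
\[
m(a+b)\le m(a)+m(b)
+\frac1R\left(\frac{2\pi\la X,wY\ra}\lambda+\frac C{\lambda^4}+o(1)\right)
\qquad\text{as }R\to\infty,
\]
with $C$ independent of $\lambda$ and $R$. Choose $\lambda$ so large that the sum
of the first two terms in parentheses is negative. Then choose $R$ large.
\end{proof}

\subsection{Existence of ground states}

We can now prove the main result.

\begin{thm}
\label{thm:main}
Let $G$ be a compact connected Lie group with any Higgs sector, and let
$q\in\Gamma=\pi_2(G/H)$ be indecomposable.
\begin{enumerate}[i)]
\item There is a ground state of charge $q$. It is a smooth solution of the
Yang--Mills--Higgs equations of finite energy.
\item If $q=a+b$ with $a,b\ne0$, then $m(q)<m(a)+m(b)$.
\item Every bounded minimizing sequence for $m(q)$ has a subsequence which, after
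translations and gauge transformations, converges weakly in $W^{1,2}_\loc$ to a
ground state. Along it, $F_{A_k}$, $D_{A_k}\Phi_k$, and $U(\Phi_k)^{1/2}$
converge strongly in $L^2(\R^3)$.
\end{enumerate}
Consequently, every facet vector of $L$ outside $\Lambda_0$ is the magnetic
charge of a ground state, and the charges of these ground states generate
$\pi_2(G/H)$.
\end{thm}

\begin{proof}
We claim that there is no decomposition
\be
\label{eq:decomp}
q=q_1+\dots+q_p,\qquad m(q)=m(q_1)+\dots+m(q_p),\qquad p\ge2,
\ee
in which every $q_i$ is nonzero and has a ground state. Suppose there is one, and
let $Q_i$ be minuscule representatives. For $i\ne j$, subadditivity gives
\[
m(q)\le m(q_i+q_j)+\sum_{l\ne i,j}m(q_l),
\]
so that $m(q_i+q_j)\ge m(q_i)+m(q_j)$. By Theorem \ref{thm:attract},
$\la Q_i,wQ_j\ra\ge0$ for all $w\in\cW$. By Lemma \ref{lem:lattice} ii), we may
choose the $Q_i$ so that $Q:=\sum Q_i$ is minuscule. Put $X:=Q_1$ and
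$Y:=Q_2+\dots+Q_p$. Then $X\ne0$, $|Y|^2\ge\sum_{i\ge2}|Q_i|^2>0$, and
$\la X,Y\ra\ge0$. Thus $Q$ is not a facet vector. This contradicts Lemma
\ref{lem:lattice} iii), and the claim is proved.

Apply Theorem \ref{thm:split} to a bounded minimizing sequence. We have $p\ge1$
because $q\ne0$, and so $p=1$ by the claim. Hence $u^1$ is a ground state of
charge $q$, which proves i). The three quantities in iii) converge weakly in
$L^2(\R^3)$, and the sum of their squared norms converges to $m(q)=E(u^1)$. So
they converge strongly. If ii) failed, then applying Theorem \ref{thm:split} to
$a$ and to $b$ would produce a decomposition (\ref{eq:decomp}). The last sentence
follows from Lemma \ref{lem:lattice} iii) and iv) and Theorem \ref{thm:tail} i).
\end{proof}

\section{Examples and grand unified theories}
\label{sec:examples}

To apply Theorem \ref{thm:main}, one only has to compute with a lattice. We do
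this in three cases, in each of which the Higgs sector is arbitrary. We then give
a decomposable charge that has no ground state.

For $Q\in L$, the average of the vectors $wQ$ over $w\in\cW$ is the orthogonal
projection of $Q$ to the center of $\fh$. It depends only on $q=[Q]$, and we
denote it by $z(q)$. The homomorphism $z$ has finite kernel, since the
fundamental group of a compact semisimple group is finite.

\subsection{Monopoles of unit charge}

\begin{cor}
\label{cor:unit}
If $\pi_2(G/H)\cong\Z$, then both generators have ground states.
\end{cor}

\begin{proof}
Write a generator as $1=a+b$ with nonzero integers $a$ and $b$. Then $ab<0$. Let
$X$ and $Y$ be shortest representatives of $a$ and $b$. Averaging the inequality
$\nu(1)\le|X+wY|^2$ over $w\in\cW$ gives
\[
\nu(1)\le\nu(a)+\nu(b)+2ab\,|z(1)|^2<\nu(a)+\nu(b).\qedhere
\]
\end{proof}

The hypothesis holds whenever $G$ is semisimple and $\pi_1(K)\cong\Z$, because
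$\Gamma$ then has finite index in $\pi_1(K)$. This includes every breaking of a
semisimple group in which $K$ is the gauge group $S(U(3)\times U(2))$ of the
Standard Model, or the group $U(3)$ of color and electromagnetism. For instance,
take $SU(5)$ with an adjoint Higgs field and a quartic potential, at any values
of the couplings for which Definition \ref{defn:sector} holds with
$H=S(U(3)\times U(2))$. There is then a ground state with magnetic charge
\be
Q=i\,\mathrm{diag}(0,0,1,-1,0).
\ee
The corollary applies equally to $\mathrm{Spin}(10)$ and $E_6$, with any number
of Higgs multiplets and with possibly disconnected $H$.

\subsection{Unbroken groups of maximal rank}

\begin{cor}
\label{cor:roots}
Suppose that $\fg$ is simple and that $H$ has the same rank as $G$. Then every
short coroot of $G$ that is not in $\Lambda_0$ is the magnetic charge of a ground
state.
\end{cor}

\begin{proof}
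Here $L$ is the coroot lattice of $G$, and the short coroots have minimal length
among its nonzero vectors. Such a vector $Q$ is a facet vector. Indeed, $Q=X+Y$
with $X,Y\ne0$ and $\la X,Y\ra\ge0$ would give $0<|X|<|Q|$.
\end{proof}

For $SU(n)$ broken to its maximal torus, this gives a ground state for each of
the $n(n-1)$ coroots. For an adjoint Higgs field with vanishing potential, the
mass of a non-simple positive coroot is the sum of the masses of its simple
constituents \cite{We}. By Theorem \ref{thm:main} ii), the constituents are
strictly bound in every theory covered by Definition \ref{defn:sector}.

\subsection{Monopoles with purely non-abelian charge}

\begin{cor}
\label{cor:simple}
If $\fh$ is simple, then every charge has a ground state, and
$m(a+b)<m(a)+m(b)$ for all nonzero $a,b\in\Gamma$.
\end{cor}

\begin{proof}
Let $X$ and $Y$ be shortest representatives of nonzero charges $a$ and $b$. The
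function $w\mapsto\la X,wY\ra$ has mean zero. It is not identically zero, because
$\cW$ acts irreducibly on $\ft$. So it takes a negative value, and
$\nu(a+b)<\nu(a)+\nu(b)$. Every nonzero charge is therefore indecomposable and
has a ground state. Theorem \ref{thm:attract} gives the strict inequality.
\end{proof}

Every closed subgroup of $G$ is the stabilizer of a vector in some representation
\cite{Mo}. It is then the unbroken group of a Higgs sector: take for $U$ the
squared distance to the orbit, cut off smoothly to a positive constant. Breaking
$SU(3)$ to $SO(3)$ gives $\Gamma=\Z_2$. Breaking $SU(n^2-1)$ to the image
$SU(n)/\Z_n$ of the adjoint representation gives $\Gamma=\Z_n$. The fluxes in
these examples are the $SO(3)$ and $SU(n)/\Z_n$ fluxes computed in \cite{Pa}.
Corollary \ref{cor:simple} shows that each of them is carried by a smooth stable
monopole.

\subsection{A charge without a ground state}

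\begin{prop}
\label{prop:sharp}
There is a Higgs sector with a nonzero charge $q$ that has no ground state,
although $\nu(q)\le\nu(a)+\nu(b)$ whenever $q=a+b$.
\end{prop}

\begin{proof}
Let $G=SU(2)\times SU(2)$ act on $V=\mathfrak{su}(2)\oplus\mathfrak{su}(2)$, and
put
\[
U:=U_1+U_2+U_1U_2,\qquad U_i:=(1-|\phi_i|^2)^2 .
\]
This is a Higgs sector, and $\Gamma=L=\Z^2$ with orthogonal axes. The charge
$q=(1,1)$ satisfies the stated inequality. A configuration consists of two
$SU(2)$ configurations $u_1$ and $u_2$, and its energy is
$E_0(u_1)+E_0(u_2)+\int U_1U_2$. Here $E_0$ is the energy of the $SU(2)$ theory
with potential $(1-|\phi|^2)^2$. Let $m_0$ be the infimum of $E_0$ in charge $1$.
Subadditivity gives $m(1,1)\le2m_0$. In a ground state of charge $(1,1)$, both
$u_i$ would therefore minimize $E_0$, and $U_1U_2$ would vanish identically.

For a solution of the $SU(2)$ theory, the function $h:=1-|\Phi|^2$ tends to zero
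at infinity and satisfies $-\Delta h+4|\Phi|^2h=2|D_A\Phi|^2\ge0$. By the strong
maximum principle, either $h>0$ everywhere or $h\equiv0$. In the second case the
charge is zero. Hence $U_1U_2>0$ everywhere, which is a contradiction.
\end{proof}

\begin{rmk}
A decomposable charge may still have a ground state for particular potentials, as
is argued for $SU(5)$ in \cite{GH}. We do not know whether every decomposable
charge fails to have one for some Higgs sector with the given $G$ and $H$.
\end{rmk}

\appendix

\section{Compactness and regularity}

We state here the standard analytic facts used above. In dimensions two and
three, gauge transformations of class $W^{2,2}_\loc$ are continuous, and they act
continuously on connections and sections of class $W^{1,2}_\loc$.

\begin{thm}[Uhlenbeck \cite{Uh}; see also \cite{Weh}, Theorems A, A$'$, and B]
\label{thm:uhlenbeck}
Consider a principal bundle with compact structure group over $\R^3$ or $S^2$,
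and let $E_1>0$.
\begin{enumerate}[i)]
\item Every sequence of $W^{1,2}_\loc$ connections with $\int|F|^2\le E_1$ has a
subsequence that converges weakly in $W^{1,2}_\loc$ after $W^{2,2}_\loc$ gauge
transformations.
\item There are $r_0>0$ and $C$ such that, on every ball of radius $r_0$, each
such connection has a $W^{2,2}$ gauge in which $d^*A=0$ and
$\|A\|_{W^{1,2}}\le C$.
\end{enumerate}
\end{thm}

Part ii) follows from the small-curvature statement by rescaling, since the
dimension is less than four.

\begin{rmk}
\label{rmk:smoothgauge}
Smooth gauge transformations are dense among those of class $W^{2,2}_\loc$. So
the transformations in i) may be taken to be smooth. Moreover, by composing them
with smooth approximations of a fixed transformation, one can replace the weak
limit by any $W^{2,2}_\loc$ gauge transform of it.
\end{rmk}

\begin{lem}
\label{lem:regularity}
Let $u=(A,\Phi)$ be a $W^{1,2}_\loc$ pair on $\R^3$ with finite energy and
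bounded $\Phi$. Suppose that its first variation vanishes in all smooth compactly
supported directions. Then $u$ is $W^{2,2}_\loc$ gauge equivalent to a smooth
pair, and $e(u)\to0$ uniformly at infinity.
\end{lem}

\begin{proof}
By density, the first variation vanishes in all compactly supported $W^{1,2}$
directions, so the hypothesis is gauge invariant. In the gauges of Theorem
\ref{thm:uhlenbeck} ii), the equations have the form
\begin{align*}
\Delta A&=A*\nabla A+A*A*A+\Phi*\nabla\Phi+A*\Phi*\Phi,\\
\Delta\Phi&=A*\nabla\Phi+A*A*\Phi+\tfrac12\nabla U(\Phi),
\end{align*}
where $*$ denotes multilinear expressions with constant coefficients. Since
$A\in L^6$ and $\Phi\in L^\infty$, the right sides are in $L^{3/2}$. Interior
estimates put $u$ in $W^{2,3/2}\subset W^{1,3}$ on a smaller ball. The right
sides are then in $L^s$ for all $s<3$, which puts $u$ in $W^{1,s}$ for all
$s<\infty$. One more step gives $C^{1,\alpha}$ bounds, and Schauder estimates
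give bounds on all derivatives. These bounds are independent of the center of the
ball.

The transition functions between two such gauges solve first-order equations with
smooth coefficients, so they are smooth. They define a smooth bundle over $\R^3$,
and a trivialization of it gives the required global gauge. Finally, $e(u)$ is
integrable and has bounded gradient, so it tends to zero at infinity.
\end{proof}

\begin{lem}
\label{lem:sphere}
A weak Yang--Mills connection of class $W^{1,2}$ on a $K$-bundle of flux $q$ over
$S^2$ is $W^{2,2}$ gauge equivalent to a smooth connection isomorphic to $B_Q$,
for some $Q\in\Lambda$ with $[Q]=q$.
\end{lem}

\begin{proof}
Smoothness follows as in Lemma \ref{lem:regularity}, with $\Phi$ absent. By
\cite[Section 6]{AB}, every smooth Yang--Mills connection on $S^2$ is induced
from the unit Dirac connection by a homomorphism $U(1)\to K$. Such a homomorphism
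is conjugate to one with image in $T$. Comparing fluxes gives $[Q]=q$.
\end{proof}

\section*{Index of notation}

\begin{longtable}{c|l|l}
\hline
Notation & Description & Location\\
\hline
$V,\ U,\ v$ & Higgs sector & Def \ref{defn:sector}\\
$M,\ H,\ K$ & vacuum manifold, unbroken group, its identity component
 & Sec \ref{sec:charges}\\
$\cN,\ \Pi$ & tubular neighborhood of $M$ and its projection
 & Sec \ref{sec:charges}\\
$\Gamma,\ m(q)$ & group of charges, infimum of the energy
 & Sec \ref{sec:charges}\\
$L,\ \Lambda_0,\ \cW$ & magnetic lattice, coroot lattice, Weyl group of $K$
 & Sec \ref{sec:flux}\\
$B_Q$ & Dirac connection of type $Q$ & Sec \ref{sec:flux}\\
$\nu(q)$ & Coulomb self-energy & Def \ref{defn:indec}\\
$\bar\Phi$ & averaged Higgs field & Lem \ref{lem:average}\\
$B,\ W,\ n$ & unbroken connection and massive fields & Sec \ref{sec:far}\\
$\cM,\ y,\ J$ & massive energy, rescaled magnetic energy, cost
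 & Sec \ref{sec:far}
\end{longtable}

\end{document}
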